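\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Comp}{\mathbb C}
\newcommand{\tr}{\mathrm{T}}
\newcommand{\G}{\mathcal G}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\RP}{\mathbb{RP}^2}

\begin{document}

\title{$\mathcal Z$-absorption without the small boundary property or comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $\mathcal Z$-absorption of a simple nuclear C*-algebra forces neither the small boundary property nor dynamical comparison on its C*-diagonals. A minimal principal amenable \'etale groupoid is constructed which does not have the small boundary property, although its C*-algebra absorbs the CAR algebra and has a Bauer simplex of traces.

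Moreover, every infinite-dimensional simple unital AF algebra is the C*-algebra of a minimal principal amenable \'etale groupoid without comparison. The obstructions are obtained from the Segal conjecture for $2$-groups.
\end{abstract}

\maketitle

\section{Introduction}

The small boundary property (SBP) of \cite{LW} and the comparison property of \cite{Kerr} are the two dynamical conditions through which crossed products are shown to absorb the Jiang-Su algebra $\mathcal Z$ (\cite{EN17}, \cite{Kerr}). For free actions of amenable groups, the two together amount to almost finiteness (\cite{KS}). Both conditions make sense for an arbitrary C*-diagonal $D\subseteq A$, and every unital stably finite classifiable C*-algebra has a C*-diagonal (\cite{Li}). Elliott and Niu took this point of view in \cite{EN24}. They defined the (SBP) for the pair $(D, \tr(A))$ and derived it from approximate divisibility of the pair. When $\tr(A)$ is a Bauer simplex, they verified it for actions with the uniform Rokhlin property and for AH algebras with diagonal maps. For crossed products, a characterization by a relative form of uniform property $\Gamma$ is given in \cite{KW}.

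The question behind these results is whether regularity of the algebra $A$ alone forces regularity of the diagonal. Recent work points in that direction. For minimal homeomorphisms, $\mathcal Z$-absorption implies the (SBP) (\cite{OAI}). It implies mean dimension zero for free minimal actions with the uniform Rokhlin property and for simple AH algebras with diagonal maps (\cite{EN26}). On zero-dimensional spaces, where the (SBP) is trivial, every action of a countably infinite amenable group has comparison (\cite{GL}); see \cite{ET} for minimal amenable ample groupoids.

In this paper, the question is answered in the negative for both conditions. No twist is needed, and the groupoids are increasing unions of compact open subgroupoids.

\begin{thm}[Theorem \ref{main-SBP}]\label{int-SBP}
There is a minimal principal amenable \'etale groupoid $\G$, with compact metrizable unit space, such that
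\begin{enumerate}
\item $A=\Cr(\G)$ is a simple unital AH algebra with $A\cong A\otimes \mathrm M_{2^\infty}$ (so $A\cong A\otimes\mathcal Z$),
\item $\tr(A)$ is a Bauer simplex, and
\item $\G$ does not have the (SBP), and neither does $\G\times\G$.
\end{enumerate}
\end{thm}

So the (SBP) is not a property of the ambient algebra, and the Bauer simplex theorems of \cite{EN24} do not extend to C*-diagonals, even those of classifiable algebras. The statement on $\G\times\G$ gives a negative answer to the question on tensor products in Remark 3.12 of \cite{EN24} (Corollary \ref{cor-pairs}).

Comparison can fail in even simpler algebras:

\begin{thm}[Theorem \ref{main-AF}]\label{int-AF}
Every infinite-dimensional simple unital AF algebra is isomorphic to $\Cr(\G)$ for a minimal principal amenable \'etale groupoid $\G$ which does not have comparison. In particular, the CAR algebra has a C*-diagonal which has the (SBP) but does not have comparison.
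\end{thm}

The idea is as follows. A finite covering with fibre $\Omega$ defines a principal groupoid, and the C*-algebra of this groupoid is the endomorphism algebra of the flat vector bundle with fibre $\Comp[\Omega]$. The diagonal depends on the monodromy action on the set $\Omega$, but the algebra depends only on the linear representation. For a generalized quaternion group $P$ and $\Omega=P\sqcup P/[P,P]$, the representation $\Comp[\Omega]$ is twice another representation, while all but four points of $\Omega$ lie in a single orbit. The first fact produces a central sequence of $2\times2$ matrix algebras. The second, through a theorem of Borsuk-Ulam type, prevents any comparable division of the diagonal.

The difference between a permutation action and its linearization is familiar from Sunada's construction of isospectral manifolds (\cite{Sunada}). The point evaluations below are those of Goodearl (\cite{Goodearl}), and the device of keeping an obstruction alive by rapidly increasing dimensions is due to Villadsen (\cite{Villadsen}). Borsuk-Ulam theorems were used against Rokhlin towers and shift embeddings in \cite{TTY} and \cite{DL}. The deduction of such theorems for $p$-groups from the Segal conjecture goes back to Bartsch (\cite{Bartsch}); Lemma \ref{step} is a parametrized form of it.

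The groupoids constructed here do not come from group actions. Whether $\mathcal Z$-absorption implies the (SBP) for free minimal actions of arbitrary amenable groups is not decided by this paper.

\section{Small boundary property and comparison}

All groupoids are second countable, Hausdorff, \'etale, and principal, with compact unit space $X$. Such a groupoid $\G$ is regarded as an equivalence relation on $X$, with $(x,y)$ the arrow of source $y$ and range $x$. A Borel probability measure $\mu$ on $X$ is invariant if $\mu(s(W))=\mu(r(W))$ for every open bisection $W$. The subalgebra $\mathrm C(X)\subseteq\Cr(\G)$ is a C*-diagonal, restriction identifies $\tr(\Cr(\G))$ with the set $\mathcal M(\G)$ of invariant probability measures, and $\Cr(\G)$ is simple if $\G$ is minimal (\cite{Renault}, \cite{Kumjian}).

\begin{defn}
The groupoid $\G$ has the (SBP) if $X$ has a base of open sets $O$ such that $\mu(\partial O)=0$ for all $\mu\in\mathcal M(\G)$. This is the (SBP) of the pair $(\mathrm C(X),\tr(\Cr(\G)))$ in the sense of Definition 2.2 of \cite{EN24}.

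For open sets $U,V\subseteq X$, write $U\prec V$ if every compact subset of $U$ is covered by the sources of finitely many open bisections whose ranges are pairwise disjoint subsets of $V$. The groupoid $\G$ has comparison if $U\prec V$ whenever $U$ and $V$ are non-empty open sets with $\mu(U)<\mu(V)$ for all $\mu\in\mathcal M(\G)$.
\end{defn}

If $\G$ has the (SBP), then so does $\G\times\G$, since the marginals of an invariant measure are invariant and $\partial(O\times O')\subseteq(\partial O\times X)\cup(X\times\partial O')$.

\begin{lem}\label{odd}
Let $U\subseteq X$ be clopen, and let $\alpha$ be a fixed point free involution of $U$ whose graph is an open bisection of $\G$. If $\G$ has the (SBP), then there is a continuous function $h:U\to\Real$ such that $h\circ\alpha=-h$ and $\mu(h^{-1}(0))=0$ for all $\mu\in\mathcal M(\G)$.
\end{lem}

\begin{proof}
Write $U=O_1\cup\cdots\cup O_m$, where each $O_i$ is open, is disjoint from $\alpha(O_i)$, and has boundary of measure zero for all $\mu\in\mathcal M(\G)$. Let $K$ be the union of the sets $\partial O_i$ and $\alpha(\partial O_i)$. It is closed, $\alpha$-invariant, and of measure zero for all $\mu\in\mathcal M(\G)$. On $U\setminus K$, the function $i(x)=\min\{i:x\in O_i\}$ is locally constant, and $i(\alpha(x))\neq i(x)$. Pick a continuous $\alpha$-invariant function $d:U\to[0,1]$ with zero set $K$. Define $h=0$ on $K$ and
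$$h(x)=\mathrm{sign}\big(i(\alpha(x))-i(x)\big)\,d(x),\quad x\in U\setminus K.$$
Then $h$ is continuous, $h\circ\alpha=-h$, and $h^{-1}(0)=K$.
\end{proof}

\begin{lem}\label{limit}
Let $\G$ be the union of compact open subgroupoids $X\subseteq\G_1\subseteq\G_2\subseteq\cdots$. Let $K\subseteq X$ be closed, and let $c>0$. If for each $n$ some $\G_n$-class has at least the proportion $c$ of its points in $K$, then $\mu(K)\geq c$ for some $\mu\in\mathcal M(\G)$.
\end{lem}

\begin{proof}
A probability measure $\mu$ is invariant if, and only if,
$$\int\sum_y a(x,y)\,d\mu(x)=\int\sum_y a(y,x)\,d\mu(x),\quad a\in\mathrm C_c(\G).$$
The uniform measure $\mu_n$ on the given $\G_n$-class satisfies this equation when $a$ is supported in $\G_n$. Hence any weak* limit point $\mu$ of $(\mu_n)$ is invariant. Since $K$ is closed, $\mu(K)\geq c$.
\end{proof}

\section{A Borsuk-Ulam theorem for products}

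Let $G$ be a finite group. A $G$-complex means a $G$-CW complex, and a $G$-map means a continuous equivariant map. For finite pointed $G$-complexes $K$ and $L$, denote by
$$\{K,L\}_G=\varinjlim_V\,[S^V\wedge K,S^V\wedge L]_G$$
the group of stable $G$-maps, where $V$ runs through the finite-dimensional real representations of $G$. This group is finitely generated. For a finite $G$-complex $M$, denote by $\widetilde M$ its unreduced suspension, that is, the mapping cone of $M_+\to S^0$. It comes with a map $S^0\to\widetilde M$, which is the identity if $M=\varnothing$. Give $\RP$ the trivial action, and let $S^1\to\RP$ be the inclusion of the $1$-skeleton.

\begin{defn}
Let $Y$ and $M$ be finite $G$-complexes. Denote by
$$e_G(Y,M)\in\{Y_+\wedge S^1,\ \widetilde M\wedge\RP\}_G$$
the smash product of $Y_+\to S^0\to\widetilde M$ with $S^1\to\RP$. Say that $M$ is obstructed over $Y$ if $e_G(Y,M)\neq0$.
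\end{defn}

The class $e_G(Y,M)$ is natural for $G$-maps in both variables. If there is a $G$-map $Y\to M$, then $Y_+\to\widetilde M$ factors through the cone on $M_+$, and so $e_G(Y,M)=0$. Thus,
\begin{equation}\label{nomap}
\textrm{if $M$ is obstructed over $Y$, then there is no $G$-map $Y\to M$.}
\end{equation}
For the trivial group, the empty complex is obstructed over a point, since $S^1\to\RP$ is non-zero on mod $2$ homology.

The Segal conjecture will be used in the following form. Take a model of $EG$ whose skeleta $EG^{(k)}$ are finite.

\begin{thm}[Carlsson \cite{Carlsson}; see also \cite{AHJM}]\label{segal}
Let $G$ be a finite $2$-group, and let $K$ and $L$ be finite pointed $G$-complexes. Then any non-zero element of $\{K,L\wedge\RP\}_G$ has non-zero image in $\{EG^{(k)}_+\wedge K,L\wedge\RP\}_G$ for some $k$.
\end{thm}

To compare this with the usual statement, recall that for a finite $2$-group the map $\mathbb S\to F(EG_+,\mathbb S)$ of genuine $G$-spectra is a $2$-adic equivalence. It therefore becomes an equivalence after smashing with the mod $2$ Moore spectrum $\RP$, with $L$, and with the dual of $K$. So pulling back from $K$ to $EG_+\wedge K$ is a bijection on stable maps into $L\wedge\RP$. The groups $\{EG^{(k)}_+\wedge K,L\wedge\RP\}_G$ are finite, so there is no $\varprojlim^1$ term, and a non-zero class is detected on a skeleton.

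\begin{lem}\label{step}
Let $Q$ and $P$ be finite $2$-groups. Let $Y$ and $M'$ be finite $Q$-complexes, and let $M$ be a finite $(Q\times P)$-complex such that there is a $Q$-map $M^P\to M'$. If $M'$ is obstructed over $Y$, then there is $k$ such that $M$ is obstructed over $Y\times Z$ for every $k$-connected finite $P$-complex $Z$.
\end{lem}

\begin{proof}
Put $G=Q\times P$, and let $P$ act trivially on $Y$. Restriction of a representative to the $P$-fixed points defines a homomorphism
$$\{Y_+\wedge S^1,\widetilde M\wedge\RP\}_G\to\{Y_+\wedge S^1,\widetilde{M^P}\wedge\RP\}_Q,$$
and it sends $e_G(Y,M)$ to $e_Q(Y,M^P)$. The map $M^P\to M'$ sends the latter class to $e_Q(Y,M')$, which is non-zero. Hence $e_G(Y,M)\neq0$. By Theorem \ref{segal}, there is $k$ such that
$$e_G(Y\times EG^{(k)},M)\neq0.$$

Let $Z$ be a $k$-connected finite $P$-complex, with $Q$ acting trivially. Since $EG^{(k)}$ consists of free cells of dimension at most $k$, there is a $G$-map $EG^{(k)}\to Z$. So the non-zero class above is a pullback of $e_G(Y\times Z,M)$, and therefore $e_G(Y\times Z,M)\neq0$.
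\end{proof}

\section{The groupoid and its C*-algebra}\label{construction}

\subsection{Quaternion groups and Bratteli diagrams}

Let $P$ be a generalized quaternion group, of order $2^j$ with $j\geq3$. Its commutator subgroup has index four, and its unique involution is central. Consider the left $P$-set
$$\Omega(P)=P\sqcup P/[P,P].$$

\begin{lem}\label{quaternion}
With $P$ as above, the following statements hold.
\begin{enumerate}
\item $\Comp[\Omega(P)]\cong\rho\oplus\rho$ for a unitary representation $\rho$ of $P$.
\item For each $k$, there is a $k$-connected finite free $P$-complex $Z$ such that the reduced integral cohomology of $Z/P$ is a finite $2$-group.
\end{enumerate}
\end{lem}

\begin{proof}
The irreducible representations of $P$ have dimension one or two. Each two-dimensional one occurs twice in $\Comp[P]$ and does not occur in $\Comp[P/[P,P]]$. Each one-dimensional one occurs once in each. This proves (1).

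As a group of unit quaternions, $P$ acts freely, preserving orientation, on the sphere $S^{4d-1}\subseteq\mathbb H^d$. By the transfer, $S^{4d-1}/P$ is a closed oriented $\Int[\frac12]$-homology sphere. Remove a small open ball from it, and let $Z\subseteq S^{4d-1}$ be the preimage of what remains. Then $Z/P$ is $\Int[\frac12]$-acyclic. The space $Z$ is a compact smooth $P$-manifold, homotopy equivalent to a wedge of $(4d-2)$-spheres. With $d$ large, this proves (2).
\end{proof}

Fix the following data:
\begin{itemize}
\item a Bratteli diagram with vertex sets $\mathcal V_0=\{v_0\},\mathcal V_1,\mathcal V_2,...$, and with the set $E_n$ of edges from $\mathcal V_{n-1}$ to $\mathcal V_n$;
\item for each $n\geq1$, a vertex $v_n\in\mathcal V_n$ and a generalized quaternion group $P_n$;
\item for each $n\geq1$, an identification of $\Omega_n:=\Omega(P_n)$ with a set of edges from $v_{n-1}$ to $v_n$.
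\end{itemize}
The edges in the sets $\Omega_n$ will be called rotating, and the other edges plain. Assume that
\begin{enumerate}
\item[(a)] any two vertices in consecutive levels are joined by at least two plain edges, and
\item[(b)] there are at least $3\abs{P_1}$ edges from $v_0$ to $v_1$.
\end{enumerate}

Denote by $F_n$ the set of paths of length $n$ starting at $v_0$, and by $F_n(v)$ the subset of those ending at $v$. Concatenation is written as $(f,g)$. The AF algebra of the diagram is
$$C=\varinjlim C_n,\quad C_n=\bigoplus_{v\in\mathcal V_n}\mathrm{End}(\Comp[F_n(v)]).$$

Put $Q=\prod_{n=1}^\infty P_n$, and regard $Q_n=P_1\times\cdots\times P_n$ as a subgroup of $Q$. Define an action of $Q$ on $F_n$ inductively by
\begin{equation}\label{action}
q(f,e)=\begin{cases}(qf,q_ne),& e\in\Omega_n,\\ (f,e),& e\in E_n\setminus\Omega_n,\end{cases}
\end{equation}
where $f\in F_{n-1}$. In other words, $Q$ moves only the longest terminal segment of a path that consists of rotating edges. The action preserves each $F_n(v)$, and it depends only on $q_1,...,q_n$. Consider the invariant subsets
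$$S_n=P_1\times\cdots\times P_n\subseteq F_n(v_n),\qquad T_n=\{f\in F_n(v_n):\textrm{the first edge of $f$ is not in $P_1$}\}.$$
Note that $S_n$ is a single free $Q_n$-orbit.

\subsection{The choice of the spaces}

For $n\geq1$, let $M_n$ be the set of functions $w:S_n\times T_n\to[0,1]$ such that
\begin{enumerate}
\item[(i)] $\sum_{g\in T_n}w(f,g)=1$ for each $f\in S_n$, and
\item[(ii)] for each $g\in T_n$, there is at most one $f\in S_n$ with $w(f,g)>0$.
\end{enumerate}
This is an invariant union of faces of a product of simplexes, and so its barycentric subdivision is a finite $Q_n$-complex.

Let $\sigma$ be the central involution of $P_1$, and let $L_n$ be the unit sphere of the real representation
$$\{\xi:S_n\times S_n\to\Real\ :\ \xi(\sigma f,f')=-\xi(f,f')\textrm{ for all }f,f'\}$$
of $Q_n\times Q_n$. Put $M_0=L_0=\varnothing$.

\begin{prop}\label{spaces}
There are $P_n$-complexes $Z_n$ as in Lemma \ref{quaternion}(2) such that, for each $n\geq1$ and with $Z_{[n]}=Z_1\times\cdots\times Z_n$,
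\begin{enumerate}
\item there is no $Q_n$-map $Z_{[n]}\to M_n$, and
\item there is no $(Q_n\times Q_n)$-map $Z_{[n]}\times Z_{[n]}\to L_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let us first construct a $Q_{n-1}$-map $M_n^{P_n}\to M_{n-1}$. Let $w\in M_n$ be fixed by $P_n$, and suppose that $w(f,g)>0$. If $p\in P_n$ fixes $g$, then $w(pf,g)>0$, so $pf=f$ by (ii), and $p=1$. Now, $P_n$ fixes any path ending in a plain edge, and the non-trivial subgroup $[P_n,P_n]$ fixes any path ending in an edge of $P_n/[P_n,P_n]$. Hence the last edge of $g$ belongs to $P_n$. For $n=1$ this is impossible, so $M_1^{P_1}=\varnothing$. For $n\geq2$, define
$$w'(f,g)=\sum_{p\in P_n}w\big((f,1),(g,p)\big),\quad f\in S_{n-1},\ g\in T_{n-1}.$$
By what was just shown, $w'$ satisfies (i). Since
$$w\big((f,1),(g,p)\big)=w\big((f,p^{-1}),(g,1)\big),$$
condition (ii) for $w$ at $(g,1)$ implies condition (ii) for $w'$ at $g$. The map $w\mapsto w'$ is continuous, and it is $Q_{n-1}$-equivariant by \eqref{action}.

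Next, a function $\xi$ fixed by $P_n\times P_n$ does not depend on the last edges of its two arguments. Therefore $L_1^{P_1\times P_1}=\varnothing$, and $L_n^{P_n\times P_n}\cong L_{n-1}$ equivariantly for $n\geq2$.

Now choose $Z_n$ inductively so that $M_n$ is obstructed over $Z_{[n]}$ and $L_n$ is obstructed over $Z_{[n]}\times Z_{[n]}$. For $n=0$ this holds, with $Z_{[0]}$ a point. For the inductive step, apply Lemma \ref{step} once to the groups $Q_{n-1}$ and $P_n$, and once to their squares. Both conditions then hold as soon as $Z_n$ is sufficiently highly connected. The proposition follows from \eqref{nomap}.
\end{proof}

\subsection{The groupoid}

Fix these spaces, and put
$$Z=\prod_{n=1}^\infty Z_n,\qquad B=Z/Q=\prod_{n=1}^\infty Z_n/P_n.$$
The action of $Q$ on $Z$ is free, and $B$ is connected. Pick a sequence $(\zeta_n)$ in $Z$ all of whose tails are dense, and denote by $b_n$ the image of $\zeta_n$ in $B$. Let
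$$Y_n=(Z\times F_n)/Q,$$
and write $[z;f]$ for the class of $(z,f)$. Then $Y_n\to B$ is a finite covering, and its fibre over the image of $z$ consists of the distinct points $[z;f]$, $f\in F_n$. By \eqref{action}, the formula
$$\pi_n([z;(f,e)])=\begin{cases}[z;f],& e\textrm{ rotating},\\ [\zeta_n;f],& e\textrm{ plain},\end{cases}$$
defines a continuous map $\pi_n:Y_n\to Y_{n-1}$. Put
$$X=\varprojlim(Y_n,\pi_n),$$
and write $x_n\in Y_n$ for the coordinates of $x\in X$.

For $n\leq N$, let $R_{n,N}$ be the set of pairs
$$\big([z;(f,g)],\,[z;(f',g)]\big)\in Y_N\times Y_N,$$
where $f,f'\in F_n$ have the same endpoint and $g$ is a path from that vertex to level $N$. Write $R_N=R_{N,N}$. By \eqref{action}, the set of pairs of paths $((f,g),(f',g))$ is $Q$-invariant. So $R_{n,N}$ is a compact \'etale equivalence relation on $Y_N$, and it is clopen in $R_N$. If $n<N$, then $\pi_N$ maps each $R_{n,N}$-class bijectively onto an $R_{n,N-1}$-class. Define
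$$\G_n=\{(x,x')\in X\times X:(x_N,x'_N)\in R_{n,N}\textrm{ for all }N\geq n\}.$$
It follows that $x\mapsto x_n$ maps each $\G_n$-class bijectively onto an $R_n$-class. Thus $\G_n\cong X\times_{Y_n}R_n$ is a compact \'etale equivalence relation on $X$. It is clopen in $\G_{n+1}$, being the set of pairs $(x,x')\in\G_{n+1}$ with $(x_{n+1},x'_{n+1})\in R_{n,n+1}$. Give
$$\G=\bigcup_{n}\G_n$$
the inductive limit topology. This is a second countable Hausdorff principal \'etale groupoid. As an increasing union of compact open subgroupoids, it is amenable.

\begin{lem}\label{minimal}
The groupoid $\G$ is minimal.
\end{lem}

\begin{proof}
Let $O'\subseteq Y_n$ be an open set such that $O=\{x\in X:x_n\in O'\}$ is non-empty. If $g\in F_m$, $m>n$, ends in a plain edge, then the image of $[z;g]$ in $Y_n$ does not depend on $z$. Let us show that $m$ and $g$ can be chosen so that this image lies in $O'$.

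Pick $x\in O$. If, for some $m>n$, one has $x_m=[z;g]$ with $g$ ending in a plain edge, then take this $g$. Otherwise $x_n=[z;f]$ with $f\in F_n(v_n)$. In this case choose $m>n$ with $[\zeta_m;f]\in O'$, and let $g$ consist of $f$, then rotating edges up to level $m-1$, and then a plain edge.

By (a), every $R_{m+1}$-class contains a point $[z;(g,e)]$ with $e\in E_{m+1}$, and the image of this point in $Y_n$ lies in $O'$. Hence every $\G_{m+1}$-class meets $O$.
\end{proof}

The obstructions will be evaluated on the following classes. For $f\in F_n(v_n)$ and $z\in Z$, let $\iota_f(z)\in X$ be the point whose $N$th coordinate is $[z;(f,1,...,1)]$ for all $N\geq n$, where $1$ denotes the edge given by the identity element of $P_j$. Each map $\iota_f:Z\to X$ is continuous. The points $\iota_f(z)$, $f\in F_n(v_n)$, are distinct and form a $\G_n$-class, and
\begin{equation}\label{equivariant}
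\iota_{qf}(qz)=\iota_f(z),\quad q\in Q_n.
\end{equation}
By fixing the coordinates after the $n$th, regard $Z_{[n]}$ as a $Q_n$-invariant subset of $Z$. Finally, consider the clopen set
\begin{equation}\label{U}
U=\{x\in X:x_1=[z;p]\textrm{ for some }z\in Z,\ p\in P_1\subseteq\Omega_1\}.
\end{equation}
Note that $\iota_f(z)\in U$ if $f\in S_n$, and that $\iota_f(z)\notin U$ if, and only if, $f\in T_n$.

\subsection{The C*-algebra}

Denote by $u_n$ the permutation representation of $Q$ on $\Comp[F_n]$. The convolution algebra of $R_n$ is
$$A_n=\{a\in\mathrm C(Z,C_n):a(qz)=u_n(q)a(z)u_n(q)^*,\ q\in Q,\ z\in Z\}.$$
This is the direct sum, over $v\in\mathcal V_n$, of the endomorphism algebras of the vector bundles $Z\times_Q\Comp[F_n(v)]$ over $B$. Let $\phi_n:A_{n-1}\to A_n$ be the pullback along $R_{n-1,n}\to R_{n-1}$, followed by extension by zero. With $m_n(u,v)$ the number of plain edges from $u$ to $v$, one has
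\begin{equation}\label{decomp}
\Comp[F_n]=\big(\Comp[F_{n-1}(v_{n-1})]\otimes\Comp[\Omega_n]\big)\oplus\bigoplus_{u,v}\big(\Comp[F_{n-1}(u)]\otimes\Comp^{m_n(u,v)}\big),
\end{equation}
and
\begin{equation}\label{phi}
\phi_n(a)(z)=\big(a(z)_{v_{n-1}}\otimes1\big)\oplus\bigoplus_{u,v}\big(a(\zeta_n)_u\otimes1\big).
\end{equation}
The group $Q$ acts by the tensor product representation on the first summand of \eqref{decomp}, and trivially on the others.

\begin{prop}\label{algebra}
The C*-algebra $A=\Cr(\G)$ has the following properties.
\begin{enumerate}
\item $A\cong\varinjlim(A_n,\phi_n)$. In particular, $A$ is a simple unital AH algebra.
\item $A\cong A\otimes\mathcal Z$. If all the numbers $m_n(u,v)$ are even, then $A\cong A\otimes\mathrm M_{2^\infty}$.
\item $\mathrm K_1(A)=0$, and the rank maps induce an isomorphism $(\mathrm K_0(A),[1])\cong(\mathrm K_0(C),[1])$.
\end{enumerate}
\end{prop}

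\begin{proof}
(1) Define $\psi_n:A_n\to\mathrm C(\G_n)\subseteq A$ by $\psi_n(a)(x,x')=a(x_n,x'_n)$. This is a unital homomorphism, and $\psi_n\circ\phi_n=\psi_{n-1}$. Since $\G_n=\varprojlim_NR_{n,N}$, the union of the ranges of the $\psi_n$ is dense in $A$. The norm of $\psi_n(a)$ is the supremum of the norms of $a$ over the $R_n$-classes in the image of $X$. In the same way, the norm of the image of $a$ in $A_N$ is the supremum over the $R_n$-classes in the image of $Y_N$. The images of the $Y_N$ are compact and decrease to the image of $X$, so the latter norms converge to $\norm{\psi_n(a)}$. Hence $A\cong\varinjlim A_n$. Simplicity follows from Lemma \ref{minimal}.

(2) By Lemma \ref{quaternion}(1), the commutant of $P_n$ on $\Comp[\Omega_n]$ contains a unital copy of $\mathrm M_2$. Let
$$H_n=\mathrm M_2\oplus\bigoplus_{u,v}\mathrm M_{m_n(u,v)}$$
act on the second tensor factors in \eqref{decomp}. These operators belong to $C_n$ and commute with $u_n(Q)$. So, as constant functions, they form a unital subalgebra of $A_n$. By \eqref{phi}, this subalgebra commutes with $\phi_n(A_{n-1})$, and by (a), it has no abelian summand. Thus $A$ is approximately divisible as a C*-algebra (\cite{BKR}), and hence $\mathcal Z$-absorbing (Theorem 2.3 of \cite{TW}).

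If the numbers $m_n(u,v)$ are even, choose a unital copy of $\mathrm M_2$ in each $H_n$. The images in $A_n$ of the first $n$ copies commute with each other, so $A_n=\mathrm M_{2^n}\otimes A_n'$, where $A'_n$ is their commutant. Moreover, $\phi_n(A'_{n-1})\subseteq A'_n$. Therefore $A\cong\mathrm M_{2^\infty}\otimes\varinjlim A'_n$, and this algebra absorbs $\mathrm M_{2^\infty}$.

(3) By Lemma \ref{quaternion}(2) and the K\"unneth formula, the reduced cohomology of each finite product of the spaces $Z_n/P_n$ is a finite $2$-group. By the Atiyah-Hirzebruch spectral sequence and continuity, every element of $\widetilde{\mathrm K}^0(B)$ or $\mathrm K^1(B)$ is annihilated by a power of $2$.

By Morita equivalence, $\mathrm K_*(A_n)=\bigoplus_{v\in\mathcal V_n}\mathrm K^*(B)$. The rank maps $\mathrm K_0(A_n)\to\mathrm K_0(C_n)$ are surjective, preserve the classes of the units, and intertwine the connecting maps. Their kernels are $\bigoplus_v\widetilde{\mathrm K}^0(B)$. Point evaluations vanish on these kernels and on $\mathrm K_1$. So, by \eqref{phi}, on these groups $\phi_n$ annihilates every summand except that of $v_{n-1}$, and on that summand it is multiplication by the class of the bundle $Z\times_Q\Comp[\Omega_n]$. By Lemma \ref{quaternion}(1), this class is divisible by $2$. Hence every element of the kernel, and every element of $\mathrm K_1(A_n)$, becomes zero after finitely many steps.
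\end{proof}

Let us also record the traces. A tracial state of $A_n$ is given by positive measures $\mu_{n,v}$, $v\in\mathcal V_n$, on $B$, of total mass one, against which the normalized fibre traces are integrated. By \eqref{phi}, the tracial states of $A$ are the sequences of such families which satisfy
\begin{equation}\label{traces}
\mu_{n-1,u}=\sum_{v\in\mathcal V_n}\frac{\abs{F_{n-1}(u)}}{\abs{F_n(v)}}\Big(\omega_n(u,v)\,\mu_{n,v}+m_n(u,v)\,\mu_{n,v}(B)\,\delta_{b_n}\Big).
\end{equation}
Here $\omega_n(u,v)$ is $\abs{\Omega_n}$ if $(u,v)=(v_{n-1},v_n)$, and is zero otherwise.

\section{The case of AF algebras}

\begin{prop}\label{nocomparison}
Let $\G$ be as in Section \ref{construction}, and let $U$ be the clopen set \eqref{U}. Then $\mu(U)\leq\frac13$ for all $\mu\in\mathcal M(\G)$, but $U\not\prec X\setminus U$. In particular, $\G$ does not have comparison.
\end{prop}

\begin{proof}
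By (b), each $\G_1$-class has at most one third of its points in $U$. This gives the estimate.

Suppose that $W_1,...,W_m$ are open bisections whose sources cover $U$ and whose ranges are pairwise disjoint subsets of $X\setminus U$. Pick continuous functions $h_i:X\to[0,1]$, with compact support in $s(W_i)$, such that $\sum_ih_i=1$ on $U$. Define
$$c(x,y)=\sum_{i=1}^mh_i(y)\,1_{W_i}(x,y),\quad (x,y)\in\G.$$
Then $c\in\mathrm C_c(\G)$, so $c$ is supported in $\G_n$ for some $n\geq1$. It has the following properties:
\begin{itemize}
\item $\sum_xc(x,y)=1$ for each $y\in U$;
\item $c(x,y)=0$ if $x\in U$;
\item for each $x$, there is at most one $y$ with $c(x,y)>0$.
\end{itemize}
The last property holds because $x$ lies in the range of at most one of the bisections.

For $z\in Z_{[n]}$, put
$$w_z(f,g)=c(\iota_g(z),\iota_f(z)),\quad f\in S_n,\ g\in T_n.$$
The point $\iota_f(z)$ lies in $U$, and the part of its $\G_n$-class outside $U$ is $\{\iota_g(z):g\in T_n\}$. So the three properties show that $w_z\in M_n$. The map $z\mapsto w_z$ is continuous, and by \eqref{equivariant} it is $Q_n$-equivariant. This contradicts Proposition \ref{spaces}(1).
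\end{proof}

To identify the algebra, the classification theorem will be used (\cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{CETWW}), in the form of Theorem A of \cite{CGSTW}. It states that unital simple separable nuclear $\mathcal Z$-absorbing C*-algebras satisfying the UCT are classified by $\mathrm K_0$ with the class of the unit, $\mathrm K_1$, the trace simplex, and its pairing with $\mathrm K_0$.

\begin{thm}\label{main-AF}
Let $C$ be an infinite-dimensional simple unital AF algebra. Then $C\cong\Cr(\G)$ for a minimal principal amenable \'etale groupoid $\G$ which does not have comparison. If $C$ has a unique tracial state, then $\G$ has the (SBP).
\end{thm}

\begin{proof}
After telescoping, $C$ has a Bratteli diagram in which any two vertices in consecutive levels are joined by at least $24$ edges. Let each $P_n$ be the quaternion group of order $8$, so that $\abs{\Omega_n}=12$, and choose the vertices $v_n$ and the rotating edges arbitrarily. Then (a) and (b) hold. Let $\G$ be the resulting groupoid, and put $A=\Cr(\G)$. By Proposition \ref{nocomparison}, $\G$ does not have comparison.

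By \eqref{traces}, the masses $\mu_{n,v}(B)$ of a tracial state of $A$ define a tracial state of $C$. This gives a continuous affine map $\tr(A)\to\tr(C)$. It is surjective: for a given tracial state of $C$, the families $(\mu_{n,v})_v$ with the prescribed masses form an inverse system of non-empty compact sets.

To see that it is injective, let $(\mu_{n,v})$ and $(\mu'_{n,v})$ have the same masses, and put
$$d_n=\sum_v\norm{\mu_{n,v}-\mu'_{n,v}}\leq2.$$
In the difference of the two equations \eqref{traces}, the point masses cancel. Therefore
$$d_{n-1}\leq\frac{12\abs{F_{n-1}(v_{n-1})}}{\abs{F_n(v_n)}}\,d_n\leq\frac12d_n,$$
and so $d_n=0$ for all $n$.

Since $B$ is connected, the trace of a projection over $A_n$ depends only on its ranks and on the masses. So this affine homeomorphism is compatible with the isomorphism of Proposition \ref{algebra}(3). Both $A$ and $C$ are unital, simple, separable, nuclear, and $\mathcal Z$-absorbing, and both satisfy the UCT. By the classification theorem, $A\cong C$.

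If $C$ has a unique tracial state, then $\G$ has a unique invariant measure. For a single measure, all but countably many of the metric balls about a given point have null boundary. So $\G$ has the (SBP).
\end{proof}

\section{The case that $\mathrm T(A)$ is a Bauer simplex}

The obstruction to comparison did not depend on the size of the orbit $S_n$. For the (SBP), this orbit must carry a definite proportion of the paths.

\begin{prop}\label{noSBP}
Let $\G$ be as in Section \ref{construction}, and assume that
$$\kappa:=\inf_n\frac{\abs{S_n}}{\abs{F_n(v_n)}}>0.$$
Then neither $\G\times\G$ nor $\G$ has the (SBP).
\end{prop}

\begin{proof}
It is enough to treat $\G\times\G$. Let $x\in U$, with $x_1=[z;p]$, and let $\alpha(x)$ be the point of the $\G_1$-class of $x$ with first coordinate $[z;\sigma p]$. This is well defined because $\sigma$ is central in $P_1$. The map $\alpha$ is a fixed point free involution of $U$, its graph is a compact open bisection, and
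\begin{equation}\label{alpha}
\alpha(\iota_f(z))=\iota_{\sigma f}(z),\quad f\in S_n,\ z\in Z.
\end{equation}

Suppose that $\G\times\G$ has the (SBP). By Lemma \ref{odd}, applied to $\alpha\times\mathrm{id}$, there is a continuous function $h:U\times X\to\Real$ such that $h(\alpha(x),x')=-h(x,x')$ and such that the closed set $K=h^{-1}(0)$ is null for every invariant measure of $\G\times\G$.

Fix $n\geq1$. For $z,z'\in Z_{[n]}$, define
$$\xi_{z,z'}(f,f')=h(\iota_f(z),\iota_{f'}(z')),\quad f,f'\in S_n.$$
By \eqref{alpha}, $\xi_{z,z'}(\sigma f,f')=-\xi_{z,z'}(f,f')$. By \eqref{equivariant}, the continuous map $(z,z')\mapsto\xi_{z,z'}$ is $(Q_n\times Q_n)$-equivariant. If it were nowhere zero, its normalization would be an equivariant map into $L_n$, contrary to Proposition \ref{spaces}(2). So $\xi_{z,z'}=0$ for some $z$ and $z'$. Then the $(\G_n\times\G_n)$-class
$$\{(\iota_f(z),\iota_{f'}(z')):f,f'\in F_n(v_n)\}$$
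has at least $\abs{S_n}^2$ points in $K$, which is at least the proportion $\kappa^2$.

Since $n$ is arbitrary, Lemma \ref{limit} gives an invariant measure $\mu$ of $\G\times\G$ with $\mu(K)\geq\kappa^2>0$. This is a contradiction.
\end{proof}

\begin{thm}\label{main-SBP}
There is a minimal principal amenable \'etale groupoid $\G$ such that $A=\Cr(\G)$ is a simple unital AH algebra, $A\cong A\otimes\mathrm M_{2^\infty}$, and $\tr(A)$ is a Bauer simplex, but neither $\G$ nor $\G\times\G$ has the (SBP). Moreover, $\G$ does not have comparison.
\end{thm}

\begin{proof}
Take one vertex at each level, and let $P_n$ have order $2^{n+2}$. Take $12$ plain edges in $E_1$, and two plain edges in $E_n$ for $n\geq2$. Then (a) and (b) hold, and
$$\kappa=\frac13\prod_{n=2}^\infty\frac{2^{n+2}}{2^{n+2}+6}>0.$$
By Propositions \ref{algebra}, \ref{nocomparison}, and \ref{noSBP}, it remains only to compute $\tr(A)$.

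Put $\theta_n=\abs{\Omega_n}/\abs{E_n}$, and note that $\sum_n(1-\theta_n)<\infty$. By \eqref{traces}, $\tr(A)$ consists of the sequences $(\mu_n)$ of probability measures on $B$ such that
$$\mu_{n-1}=\theta_n\mu_n+(1-\theta_n)\delta_{b_n},\quad n\geq1.$$
Such a sequence satisfies $\norm{\mu_n-\mu_{n-1}}\leq2(1-\theta_n)$, so it converges in norm to a probability measure $\mu$. Iterating the equation, one obtains
$$\mu_n=\Big(\prod_{j>n}\theta_j\Big)\mu+\sum_{j>n}\Big(\prod_{n<i<j}\theta_i\Big)(1-\theta_j)\,\delta_{b_j}.$$
Conversely, for any probability measure $\mu$ on $B$, this formula defines an element of $\tr(A)$. The resulting map from the probability measures on $B$ onto $\tr(A)$ is continuous and affine, and it is injective because $\prod_j\theta_j>0$. Hence $\tr(A)$ is a Bauer simplex, with $\partial\tr(A)\cong B$.
\end{proof}

\begin{cor}\label{cor-pairs}
Let $A$ be the classifiable C*-algebra of Theorem \ref{main-SBP}, and let $D=\mathrm C(X)$.
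\begin{enumerate}
\item Neither $(D,A)$ nor $(D\otimes D,A\otimes A)$ is approximately divisible in the sense of Definition 3.2 of \cite{EN24}.
\item The algebra $A$ has one C*-diagonal with the (SBP) and another without it.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem 3.5 of \cite{EN24}, an approximately divisible pair has the (SBP), and (1) follows. Let $D_2$ be the standard diagonal of $\mathrm M_{2^\infty}$. The pair $(D_2,\mathrm M_{2^\infty})$ is approximately divisible. By Corollary 3.11 of \cite{EN24}, the C*-diagonal $D\otimes D_2$ of $A\otimes\mathrm M_{2^\infty}\cong A$ has the (SBP). This proves (2).
\end{proof}

\begin{rem}
An abelian subgroup of $Q_n$ has index at least $2^n$, and so each of its orbits occupies at most the proportion $2^{-n}$ of $S_n$. Borsuk-Ulam theorems for abelian subgroups therefore control only a vanishing proportion of a class. The role of Theorem \ref{segal} in Proposition \ref{noSBP} is to control the whole orbit $S_n$.
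\end{rem}

\begin{thebibliography}{99}

\bibitem{AHJM} J.~F. Adams, J.-P. Haeberly, S.~Jackowski, and J.~P. May, \emph{A generalization of the Segal conjecture}, Topology 27 (1988), 7--21.

\bibitem{Bartsch} T.~Bartsch, \emph{On the existence of Borsuk-Ulam theorems}, Topology 31 (1992), 533--543.

\bibitem{BKR} B.~Blackadar, A.~Kumjian, and M.~R{\o}rdam, \emph{Approximately central matrix units and the structure of noncommutative tori}, K-Theory 6 (1992), 267--284.

\bibitem{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. (2) 120 (1984), 189--224.

\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear C*-algebras}, arXiv:2307.06480.

\bibitem{CETWW} J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White, and W.~Winter, \emph{Nuclear dimension of simple C*-algebras}, Invent. Math. 224 (2021), 245--290.

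\bibitem{DL} A.~Dranishnikov and M.~Levin, \emph{A free $\mathbb Z$-action by isometries on a compact metric space which is not embeddable in the cubical shift}, preprint, 2025.

\bibitem{ET} G.~Elek and \'A.~Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem{EGLN} G.~A. Elliott, G.~Gong, H.~Lin, and Z.~Niu, \emph{On the classification of simple amenable C*-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{EN17} G.~A. Elliott and Z.~Niu, \emph{The C*-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. 166 (2017), 3569--3594.

\bibitem{EN24} G.~A. Elliott and Z.~Niu, \emph{On the small boundary property, $\mathcal Z$-absorption, and Bauer simplexes}, arXiv preprint, June 2024.

\bibitem{EN26} G.~A. Elliott and Z.~Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.

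\bibitem{GL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GLN} G.~Gong, H.~Lin, and Z.~Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable C*-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem{Goodearl} K.~R. Goodearl, \emph{Notes on a class of simple C*-algebras with real rank zero}, Publ. Mat. 36 (1992), 637--654.

\bibitem{Kerr} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020), 3697--3745.

\bibitem{KS} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020), 1--31.

\bibitem{KW} G.~Kopsacheilis and W.~Winter, \emph{Uniform property $\Gamma$ and the small boundary property}, arXiv preprint, 2024.

\bibitem{Kumjian} A.~Kumjian, \emph{On C*-diagonals}, Canad. J. Math. 38 (1986), 969--1008.

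\bibitem{Li} X.~Li, \emph{Every classifiable simple C*-algebra has a Cartan subalgebra}, Invent. Math. 219 (2020), 653--699.

\bibitem{LW} E.~Lindenstrauss and B.~Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000), 1--24.

\bibitem{OAI} OpenAI, \emph{Radius of comparison equals half the mean dimension}, preprint, September 2026, github.com/openai/math.

\bibitem{Renault} J.~Renault, \emph{A groupoid approach to C*-algebras}, Lecture Notes in Mathematics 793, Springer, 1980.

\bibitem{Sunada} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. (2) 121 (1985), 169--186.

\bibitem{TWW} A.~Tikuisis, S.~White, and W.~Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. (2) 185 (2017), 229--284.

\bibitem{TW} A.~S. Toms and W.~Winter, \emph{$\mathcal Z$-stable ASH algebras}, Canad. J. Math. 60 (2008), 703--720.

\bibitem{TTY} M.~Tsukamoto, M.~Tsutaya, and M.~Yoshinaga, \emph{$G$-index, topological dynamics and the marker property}, Israel J. Math. 251 (2022), 737--764.

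\bibitem{Villadsen} J.~Villadsen, \emph{On the stable rank of simple C*-algebras}, J. Amer. Math. Soc. 12 (1999), 1091--1102.

\end{thebibliography}

\end{document}
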